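\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\act}{\!\curvearrowright\!}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\bX}{\mathfrak{b}_X}
\newcommand{\csx}{C^*_{\la_{\G/\G_x}}(\G)}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\ind}{ind}
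\DeclareMathOperator{\inc}{in}
\DeclareMathOperator{\out}{out}

\title{Boundary actions and infiniteness of quasi-regular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinite projections in the $C^*$-algebras generated by germinal representations of a boundary action which is not topologically free modulo its kernel. Kalantar and Scarparo proved that these algebras are traceless, and determined which point stabilizers give simple ones.

We show that some matrix algebra over each of them is properly infinite. If a bounded number of translates of every non-empty open set covers the boundary, then the simple ones are purely infinite. This was known for extreme boundaries.

For general boundaries the first result is optimal: for every $n$, a finitely generated simple group has a boundary whose generic quasi-regular representation generates a simple $C^*$-algebra $A$ with $M_n(A)$ finite and $M_{n+1}(A)$ properly infinite.
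\end{abstract}

\maketitle

\section{Introduction}

Boundary actions determine whether the reduced $C^*$-algebra of a discrete group $\G$ is simple and whether it has a unique trace (\cite{KK,BKKO}). In \cite{KS}, Kalantar and Scarparo carried this theory over to the germinal representations $\pi$ of a $\G$-boundary $X$, among which are the quasi-regular representations $\la_{\G/\G_x}$, $x\in X$. They proved that $C^*_\pi(\G)$ has a unique boundary map, and drew two conclusions. First, $\csx$ is simple iff the group of germs $\G_x/\G_x^0$ is amenable. Second, if $N$ denotes the kernel of the action, then $C^*_\pi(\G)$ is traceless iff $\G/N\act X$ is not topologically free.

One would like to replace ``simple and traceless'' by ``simple and purely infinite'' in these conclusions. Flores and Gondek \cite{FG}, building on work of Ozawa \cite{Oza}, did so for extreme boundaries of countable groups. For general boundaries we know of no earlier result that even excludes stable finiteness. That follows from Haagerup's theorem \cite{Haa} when the algebra is exact, as was used in \cite[Section 6]{KS}, but a traceless $C^*$-algebra can carry a quasitrace (\cite{OAI}).

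Our first result needs neither exactness nor any condition on the boundary.

\begin{theorem*}[Theorem~\ref{thm:stable}]
Let $X$ be a $\G$-boundary and $\pi$ a germinal representation. Then $M_m(C^*_\pi(\G))$ is properly infinite for some $m$ iff $\G/N\act X$ is not topologically free.
\end{theorem*}

For instance, a reduced group $C^*$-algebra with a unique trace and finite stable rank is simple (Corollary~\ref{cor:sr}). We obtain pure infiniteness under the following condition.

\begin{definition*}
A compact $\G$-space $X$ has \emph{finite covering number} if there is $n$ such that every non-empty open subset of $X$ has $n$ translates which cover $X$.
\end{definition*}

Extreme boundaries satisfy this with $n=2$. So do, for some $n$, all boundaries with a compressible open set and all the filling actions of \cite{JR}.

\begin{theorem*}[Theorem~\ref{thm:pi} and Corollary~\ref{cor:pi}]
Let $X$ be a $\G$-boundary with finite covering number, and $x\in X$. Then $\csx$ is simple and purely infinite iff $\G_x/\G_x^0$ is amenable and $\G/N\act X$ is not topologically free.
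\end{theorem*}

The classical criteria for crossed products (\cite{LS,JR}) rely on cutting down by functions on $X$, which need not belong to $C^*_\pi(\G)$. Our proofs use such functions only to estimate norms.

It remains to decide whether pure infiniteness holds for all boundaries. It does not, and the least $m$ in the first theorem can be any positive integer.

\begin{theorem*}[Theorem~\ref{thm:finite}]
For every $n\geq1$ there are a finitely generated simple group $\G$, a faithful and not topologically free $\G$-boundary $X$, and $x\in X$, such that $A=\csx$ is simple, $M_n(A)$ is finite and $M_{n+1}(A)$ is properly infinite.
\end{theorem*}

Simple $C^*$-algebras which are finite but not stably finite were first constructed by R{\o}rdam \cite{Ror}, and a twisted groupoid model for his nuclear example appears in \cite{KM}. Minimal actions of $\mathbb F_\infty$ without dynamical comparison were found by Boldrini and Prasad \cite{BP}. Our examples start from the $(m,n)$-dynamical systems of Ara, Exel and Katsura \cite{AEK}. As in \cite{Ror}, the obstruction to infiniteness involves a $\Z$-grading and characteristic classes. Here these are used to construct finite graphs on which a given operator has an approximate kernel. Further sources are credited where they are used.

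Section~\ref{sec:prelim} collects the results that we quote. The first two theorems are proved in Sections~\ref{sec:stable} and~\ref{sec:pure}. Section~\ref{sec:net} constructs the finite graphs, and Section~\ref{sec:finite} assembles them into a boundary.

\section{Preliminaries}\label{sec:prelim}

\subsection{Boundary actions}
Throughout, $\G$ is a discrete group. A \emph{$\G$-boundary} is a compact Hausdorff $\G$-space $X$ such that the orbit closure of every probability measure contains all point masses. We write $N$ for the kernel of the action, $X^g$ for the fixed set of $g$, $\G_x$ for the stabilizer of $x$, and $\G_x^0:=\{g:x\in\interior X^g\}$. Thus $\G/N\act X$ fails to be topologically free iff $\emptyset\neq\interior X^t\neq X$ for some $t\in\G$.

Let $\bX\colon\partial_F\G\to X$ be the equivariant surjection from the Furstenberg boundary, and put $\Delta_g:=\overline{\bX^{-1}(\interior X^g)}$. Note that $\bX(\Delta_g)\subset X^g$. The image under $\bX$ of a non-empty open set has non-empty interior (\cite[Lemma 2.8]{KS}).

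\subsection{Germinal representations}
Let $(\pi,\rho)$ be a nondegenerate covariant representation of $(\G,X)$. For a Borel set $V\subset X$, let $P_V$ be the corresponding spectral projection of $\rho$, so that $\pi(g)P_V\pi(g)^*=P_{gV}$. The representation is \emph{germinal} if $\pi(g)\rho(f)=\rho(f)$ whenever $f\in C(X)$ is supported in $X^g$. In that case
\begin{equation}\label{eq:germ}
\pi(g)P_V=P_V=P_V\pi(g)\qquad\text{for every open set }V\subset X^g.
\end{equation}
Each $\la_{\G/\G_x}$ is germinal (\cite[Proposition 4.3]{KS}).

\begin{theorem}[{\cite[Proposition 3.1, Theorems 4.4, 4.8 and 5.8]{KS}}]\label{thm:KS}
Let $X$ be a $\G$-boundary and $\pi$ a germinal representation.
\begin{enumerate}
\item[(i)] There is a unique equivariant unital completely positive map $\psi$ from $C^*_\pi(\G)$ to $C(\partial_F\G)$, and $\psi(\pi(g))=\one_{\Delta_g}$.
\item[(ii)] $I_\psi:=\{a:\psi(a^*a)=0\}$ is an ideal containing every proper ideal of $C^*_\pi(\G)$.
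\item[(iii)] $C^*_\pi(\G)$ has a tracial state iff $\G/N\act X$ is topologically free.
\item[(iv)] For $x\in X$, the algebra $\csx$ is simple iff $\G_x/\G_x^0$ is amenable.
\end{enumerate}
\end{theorem}

\subsection{Comparison}
Let $A$ be a unital $C^*$-algebra. For positive matrices $a,b$ over $A$, write $a\precsim b$ if $a$ is a limit of matrices $z^*bz$. For projections this is Murray--von Neumann subequivalence. We have $z^*z\precsim zz^*$ and $a+b\precsim a\oplus b$, and $a\precsim b$ holds whenever $a$ lies in the hereditary subalgebra generated by $b$. If $a\in A_+$ lies in no proper ideal, then $1\precsim a^{\oplus k}$ for some $k$. See \cite[Section 2]{KR00}.

Let $1_m$ be the unit of $M_m(A)$. This algebra is \emph{finite} if all its isometries are unitary, and \emph{properly infinite} if $1_{2m}\precsim1_m$. If $A$ is simple, then $M_m(A)$ is either finite or properly infinite (\cite{Cun}). A simple $A\neq\bC$ is \emph{purely infinite} iff $1\precsim a$ for every non-zero $a\in A_+$.

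\section{Infinite projections over germinal representations}\label{sec:stable}

The operator $1-\pi(t)$ vanishes over $\interior X^t$. We use strong proximality to find many conjugates of it of which only a few are non-zero over any one point. A scalar matrix then compresses their direct sum into a small number of coordinates.

\begin{theorem}\label{thm:stable}
Let $X$ be a $\G$-boundary, $(\pi,\rho)$ a germinal representation and $A=C^*_\pi(\G)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\G/N\act X$ is not topologically free;
\item[(ii)] $M_m(A)$ is properly infinite for some $m$;
\item[(iii)] $A$ has no normalized $2$-quasitrace;
\item[(iv)] $A$ has no tracial state.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $2$-quasitraces extend to all matrix algebras (\cite{BH}), (ii) implies (iii). Clearly (iii) implies (iv), and (iv) implies (i) by Theorem~\ref{thm:KS}.

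(i)$\implies$(ii): Take $t\in\G$ such that $V:=\interior X^t$ is neither empty nor $X$, and let $c:=1-\pi(t)$. Then $\psi(c^*c)=2(1-\one_{\Delta_t})\neq0$. By Theorem~\ref{thm:KS}(ii), $1\precsim(c^*c)^{\oplus k}$ for some $k$.

Choose $f\in C(X)$ with $0\leq f\leq\one_V$ and $\|f\|=1$. Since $X$ is a boundary, $\sup_{s\in\G}\nu(sf)=1$ for every probability measure $\nu$. By the Hahn--Banach theorem, some convex combination of translates of $f$ is everywhere larger than $1-\frac1{2k}$. We may take its coefficients rational, with a common denominator $r=2km$. This gives $s_1,\dots,s_r\in\G$ such that
\[
J(x):=\{i:x\notin s_iV\}
\]
has fewer than $m$ elements for every $x\in X$.

Let $M$ be a scalar $m\times r$ matrix any $m$ columns of which are linearly independent, such as a Vandermonde matrix. There is $\delta>0$ such that $\|M\eta\|^2\geq\delta\|\eta\|^2$ for all $\eta\in\mathcal H_\pi^{r}$ with at most $m$ non-zero coordinates.

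Let $C\in M_r(A)$ be diagonal with entries $1-\pi(s_its_i^{-1})$, and let $\eta=C\xi$. The Borel sets $Y_J:=\{x:J(x)=J\}$ partition $X$. By \eqref{eq:germ}, $P_{Y_J}\eta_i=0$ for $i\notin J$. Letting these projections act coordinatewise, we get
\[
\|M\eta\|^2=\sum_J\|MP_{Y_J}\eta\|^2\geq\delta\sum_J\|P_{Y_J}\eta\|^2=\delta\|\eta\|^2 .
\]
Thus $\delta C^*C\leq(MC)^*(MC)\precsim1_m$. Since $C^*C$ is unitarily equivalent in $M_r(A)$ to $(c^*c)^{\oplus2km}$, it follows that $1_{2m}\precsim C^*C\precsim1_m$.
\end{proof}

A simple unital $C^*$-algebra with a tracial state is stably finite, so we obtain the following refinement of Theorem~\ref{thm:KS}(iv).

\begin{corollary}\label{cor:stable}
Let $X$ be a $\G$-boundary and $x\in X$. Then $\csx$ is simple and not stably finite iff $\G_x/\G_x^0$ is amenable and $\G/N\act X$ is not topologically free.
\end{corollary}

\begin{corollary}\label{cor:sr}
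If $C^*_{\la_\G}(\G)$ has a unique trace and finite stable rank, then it is simple.
\end{corollary}

\begin{proof}
Suppose that it has a unique trace and is not simple. By \cite{KK,BKKO}, the action on $X=\partial_F\G$ is faithful, is not topologically free, and has amenable stabilizers. So $A=\csx$ is a quotient of $C^*_{\la_\G}(\G)$, and some $M_m(A)$ is properly infinite. Properly infinite algebras have infinite stable rank, whereas finite stable rank passes to quotients and matrix algebras (\cite{Rie}).
\end{proof}

\section{Pure infiniteness}\label{sec:pure}

In this section we remove the matrix amplification for boundaries with finite covering number. We first note that the values of $\psi$ can be read off small open subsets of $X$.

\begin{lemma}\label{lem:excise}
Let $X$ be a $\G$-boundary and $(\pi,\rho)$ a germinal representation. Given $b\in C^*_\pi(\G)$, $y\in\partial_F\G$ and $\varepsilon>0$, there is a non-empty open set $V\subset X$ such that $\|P_V(b-\psi(b)(y))P_V\|<\varepsilon$.
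\end{lemma}

\begin{proof}
We may assume that $b=\sum_{g\in F}c_g\pi(g)$ with $F$ finite. The complement $O$ of $\bigcup_{g\in F}\partial X^g$ is dense in $X$, so it meets the image of every neighborhood of $y$. Choose $y'$ with $|\psi(b)(y')-\psi(b)(y)|<\varepsilon$ and $x:=\bX(y')\in O$.

For $g\in F$, either $x\in\interior X^g$ and $y'\in\Delta_g$, or $gx\neq x$ and $y'\notin\Delta_g$. Take an open neighborhood $V$ of $x$ with $V\subset X^g$ in the first case and $gV\cap V=\emptyset$ in the second. Then $P_VbP_V=\psi(b)(y')P_V$.
\end{proof}

\begin{theorem}\label{thm:pi}
Let $X$ be a $\G$-boundary with finite covering number such that $\G/N\act X$ is not topologically free. Let $(\pi,\rho)$ be a germinal representation and $A=C^*_\pi(\G)$. Then $1\precsim a$ for every $a\in A_+\setminus I_\psi$. In particular, the unique simple quotient of $A$ is purely infinite.
\end{theorem}

\begin{proof}
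Let $n$ be as in the definition of finite covering number, and $\varepsilon:=\frac1{8n}$. We first prove that
\begin{equation}\label{eq:weak}
1\precsim a^{\oplus n}\qquad\text{for every }a\in A_+\setminus I_\psi .
\end{equation}
Rescale $a$ so that $(a-1)_+\notin I_\psi$, and let $e:=\min(a,1)$. Fix $y\in\partial_F\G$, let $(\sigma,\zeta)$ be the GNS representation of the state $\psi(\cdot)(y)$, and let $p\in\sigma(A)''$ be the support of $\sigma((a-1)_+)$. Then $\sigma(e)p=p$, and $1\precsim p^{\oplus k}$ for some $k$.

Since $A$ is traceless, $\sigma(A)''$ has no non-zero finite central projection. If $q$ is a central projection with $qp$ finite, then $q\precsim(qp)^{\oplus k}$ is finite, so $q=0$. Thus $p$ is properly infinite, and there is an isometry $v\in\sigma(A)''$ with $vv^*\leq p$. By Kaplansky's density theorem there is a contraction $z\in A$ with $\sigma(z)\zeta$ so close to $v\zeta$ that $b:=z^*ez$ satisfies $\psi(b)(y)>1-\varepsilon$. Note that $0\leq b\leq1$ and $b\precsim a$.

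By Lemma~\ref{lem:excise}, there is a non-empty open set $V$ such that
\[
\|P_V(1-b)\|^2\leq\|P_V(1-b)P_V\|<2\varepsilon=\tfrac1{4n}.
\]
Write $X=g_1V\cup\dots\cup g_nV$. Given a unit vector $\xi$, one of the vectors $\eta=\pi(g_i)^*\xi$ satisfies $\|P_V\eta\|\geq n^{-1/2}$, and then
\[
\|b\eta\|\geq\|P_V\eta\|-\|P_V(1-b)\eta\|\geq\tfrac12n^{-1/2}.
\]
Therefore $\sum_{i}\pi(g_i)b^2\pi(g_i)^*\geq\frac1{4n}$, which proves \eqref{eq:weak}.

The rest is the argument by which weakly purely infinite simple algebras are purely infinite (\cite{KR02}). Let $a\in A_+\setminus I_\psi$. The image $D$ of $\overline{aAa}$ in $A/I_\psi$ is a non-zero hereditary subalgebra of a simple, unital, infinite-dimensional $C^*$-algebra. So its irreducible representations are infinite-dimensional, and Glimm's lemma (\cite[Proposition 3.10]{KR00}) gives a non-zero $*$-homomorphism $C_0((0,1])\otimes M_n\to D$. The domain is projective (\cite{Lor}), so this map lifts to a $*$-homomorphism $\varphi$ into $\overline{aAa}$. If $\iota$ is the identity function on $(0,1]$, then $a':=\varphi(\iota\otimes e_{11})\notin I_\psi$. By \eqref{eq:weak},
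\[
1\precsim(a')^{\oplus n}\precsim\varphi(\iota\otimes1)\precsim a.\qedhere
\]
\end{proof}

Together with Corollary~\ref{cor:stable}, this gives the following.

\begin{corollary}\label{cor:pi}
Let $X$ be a $\G$-boundary with finite covering number, and $x\in X$. Then $\csx$ is simple and purely infinite iff $\G_x/\G_x^0$ is amenable and $\G/N\act X$ is not topologically free.
\end{corollary}

\begin{example}
Suppose that a boundary $X$ has a non-empty open subset $U$ which is \emph{compressible}, meaning that every non-empty open set contains a translate of $U$. Since finitely many translates of $U$ cover $X$, the covering number is finite.

For instance, let $T$ be Thompson's group acting on $S^1$. Let $\G$ be any group of homeomorphisms of $S^1\times S^1$ which contains $T\times T$ and permutes the circles $\{x\}\times S^1$. This is a faithful boundary action which is not topologically free, and small rectangles are compressible. It is not an extreme boundary, since the circles cannot be compressed.
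\end{example}

\section{Networks and approximate kernels}\label{sec:net}

We now prepare the examples. Fix $n\geq1$ and put $K:=n+1$. We consider graphs in which every vertex has $2K$ edges going up and $K$ edges going down. Such a graph carries a unitary matrix of size $K\times2K$. Our aim is to choose it so that it carries no isometry of size $n\times2n$.

\subsection{Networks}
Fix a set of \emph{names} $\Pi=\Pi_\uparrow\sqcup\Pi_\downarrow\sqcup\Pi_\rightarrow\sqcup\Pi_\leftarrow$, whose parts have $2K,K,2,2$ elements. Let $\chi\colon\Pi\to\Z$ take the values $1,-1,0,0$ on these parts. Let $S$ be the set of ordered pairs $(p,q)$ of names from parts marked by opposite arrows, and $S^*$ the set of words in $S$. Put $\chi(p,q):=\chi(p)$ and extend $\chi$ additively to $S^*$.

A \emph{network} is a set $\Omega$ of vertices together with a partial matching of the set $\Omega\times\Pi$ of \emph{ports}, in which $(v,p)$ may be joined to $(v',q)$ only if $s=(p,q)\in S$. When they are joined, we write $\theta_s(v)=v'$. Unjoined ports are \emph{free}. We write $\Sigma\subset\Omega$ if all vertices and joins of $\Sigma$ belong to $\Omega$.

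The partial bijection $\theta_s$ induces a partial isometry $u_s$ on $\ell^2(\Omega)$, and $u_{(p,q)}^*=u_{(q,p)}$. For words we put $\theta_{sw}:=\theta_s\theta_w$ and $u_{sw}:=u_su_w$, the empty word $\emptyset$ acting as the identity.

\begin{definition}
A \emph{polynomial} $R$ is a finitely supported family $(R_w)_{w\in S^*}$ of complex $n\times2n$ matrices. On a network $\Omega$ it defines the operator
\[
R_\Omega:=\sum_wR_w\otimes u_w\colon\ell^2(\Omega,\bC^{2n})\to\ell^2(\Omega,\bC^n).
\]
A finite network $\Sigma$ \emph{defeats} $R$ if there is a unit vector $\xi\in\ell^2(\Sigma,\bC^{2n})$ such that $\|R_\Omega\xi\|<\frac12$ for every network $\Omega\supset\Sigma$.
\end{definition}

A network is \emph{graded} if it is equipped with an integer-valued height function $h$ such that $h(\theta_sv)=h(v)+\chi(s)$. A finite graded network always has a free port with name in $\Pi_\uparrow$, at a vertex of maximal height.

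A \emph{tile} is a finite connected graded network $\Theta$ with at least two free ports of each name. Its \emph{translate} $\Theta^j$ is obtained by adding $j$ to all heights. A graded network is \emph{tiled by $\Theta$} if it is obtained from a disjoint union of translates of $\Theta$ by joining some free ports. To any free port of such a network we can attach a new translate of $\Theta$, using any opposite name we like.

\subsection{Integer flows}
Let $\cF$ be the set of sequences $f=(f_i)_{i\in\Z}$ of the form
\begin{equation}\label{eq:flow}
f_i=b_i+K(2a_i-a_{i-1}),
\end{equation}
where $a,b$ are finitely supported integer sequences, $b_i\leq n$ for all $i$, and $b_0<0$. One may think of $a_i$ as a flow along each edge between heights $i$ and $i+1$. For a tile $\Theta$ let $(\Theta f)_j:=\sum_{v\in\Theta}f_{h(v)+j}$. For a finitely supported sequence $\alpha$ with positive and negative parts $\alpha^\pm$, put
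\[
D(\alpha):=\sum_i2^i\alpha_i^-,\qquad H_j(\alpha):=\sum_{i\leq j}2^i\alpha^+_i.
\]

\begin{definition}
A tile $\Theta$ is \emph{stiff} if there is $C>0$ such that, for all $f\in\cF$ and $j\in\Z$,
\[
D(\Theta f)>0\qquad\text{and}\qquad H_j(\Theta f)\leq C\,(2^j+D(\Theta f)).
\]
\end{definition}

We will use the first condition. The second allows it to be passed on to larger tiles.

\begin{lemma}\label{lem:stiff}
\begin{enumerate}
\item[(i)] There is a stiff tile.
\item[(ii)] Let $\Theta$ be stiff and let $\Sigma$ be a finite connected network tiled by $\Theta$. Then a translate of $\Sigma$ is contained in a stiff tile $\Theta'$ which is tiled by $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f$ be as in \eqref{eq:flow}. Since $b_i<K$ and $a$ is integer-valued, $f_i\geq0$ implies $a_{i-1}\leq2a_i$. If this held for all $i$, then finiteness of the support would give both $a\leq0$ and $a\geq0$, so $f_0=b_0<0$. Hence there is a largest $m$ with $f_m<0$. We have $2^m\leq D(f)$, and $a_j\leq0$ for $j\geq m$. For such $j$,
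\[
\sum_{i\leq j}2^if_i=\sum_{i\leq j}2^ib_i+2^{j+1}Ka_j\leq2n\,2^j.
\]
Therefore $H_j(f)\leq2n\max(2^j,2^m)+D(f)\leq(2n+1)(2^j+D(f))$ for all $j\in\Z$.

Let $\Theta$ be a path with three vertices of height $0$ whose two edges use four different names. It is a tile, and $\Theta f=3f$, so it is stiff.

(ii) Attach a new translate of $\Theta$ to a free port of $\Sigma$ with name in $\Pi_\uparrow$, and shift heights so that it is $\Theta^0$. At each height, $\Theta$ has equally many free ports with names in $\Pi_\rightarrow$ and in $\Pi_\leftarrow$, and at some height this number is non-zero. We can therefore prolong the new copy to a chain of $L\geq2$ copies of $\Theta^0$, consecutive copies being joined by one horizontal edge. Each of them loses at most one free port of each name, so the resulting network $\Theta'$ is a tile.

Let $\Sigma$ consist of $\Theta^{j_1},\dots,\Theta^{j_r}$, and put $J:=\max|j_k|$ and $B:=2^Jr$. For $f\in\cF$, the sequences $\alpha:=\Theta f$ and $\alpha':=\Theta'f$ satisfy $\alpha'_i=L\alpha_i+\sum_k\alpha_{i+j_k}$. Hence
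\[
L\alpha_i^-\leq(\alpha'_i)^-+\sum_k\alpha^+_{i+j_k}.
\]
Let $m$ be the largest index with $\alpha_m<0$, so that $2^m\leq D(\alpha)$. Multiplying by $2^i$ and summing over $i\leq m$, we get
\[
LD(\alpha)\leq D(\alpha')+BH_{m+J}(\alpha)\leq D(\alpha')+BC(2^J+1)D(\alpha).
\]
Take $L\geq BC(2^J+1)+2$, which does not depend on $f$. Then $D(\alpha')\geq D(\alpha)>0$, and
\[
H_j(\alpha')\leq(L+B)H_{j+J}(\alpha)\leq2^JC(L+B)(2^j+D(\alpha')).\qedhere
\]
\end{proof}

\subsection{A cohomological index}
Let $F$ be a finite-dimensional complex vector space, and let $\gamma\in H^2(\bP(F);\mathbb Q)$ be the first Chern class of the tautological line bundle. For an open set $U\subset\bP(F)$, let $\ind U$ be the least $k\geq0$ with $\gamma^k|_U=0$. Thus $\ind\emptyset=0$ and $\ind\bP(F)=\dim F$. This is a version of the index of Fadell and Rabinowitz \cite{FR}, and we recall two of its standard properties.

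\begin{lemma}\label{lem:index}
\begin{enumerate}
\item[(i)] If $U,U'\subset\bP(F)$ are open and disjoint, then $\ind U+\ind U'\leq\dim F$.
\item[(ii)] Let $r_e\colon Z\to F_e$ be finitely many linear maps between finite-dimensional spaces, and let $U_e\subset\bP(F_e)$ be open. Suppose that for every non-zero $z\in Z$ there is $e$ with $r_ez\neq0$ and $[r_ez]\in U_e$. Then $\dim Z\leq\sum_e\ind U_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise there are $0\leq k<\ind U$ and $0\leq k'<\ind U'$ with $k+k'=\dim F-1$. Then $U$ and $U'$ carry rational cycles which pair non-trivially with $\gamma^k$ and $\gamma^{k'}$. These cycles have non-zero intersection number in $\bP(F)$, although their supports are disjoint.

(ii) The open sets $O_e:=\{[z]:r_ez\neq0,\ [r_ez]\in U_e\}$ cover $\bP(Z)$. The map $O_e\to U_e$ pulls the tautological bundle back to the tautological bundle, so $\gamma^{\ind U_e}$ vanishes on $O_e$ and lifts to $H^*(\bP(Z),O_e)$. The product of these lifts lies in $H^*(\bP(Z),\bigcup_eO_e)=0$.
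\end{proof}

\subsection{Approximate kernels}
The next result is the main step. The freedom to glue ports in all possible ways plays the role that it has in Marks's arguments for matchings \cite{Mar}, with the index in place of counting.

\begin{proposition}\label{prop:defeat}
Let $\Theta$ be a stiff tile and $R$ a polynomial. Then $R$ is defeated by a finite connected network tiled by $\Theta$.
\end{proposition}

\begin{proof}
Suppose not. We will find $f\in\cF$ with $\Theta f\geq0$, contradicting $D(\Theta f)>0$.

\smallskip\noindent\emph{Step 1: local solutions.}
Let $W\subset S^*$ be a finite set which contains $\emptyset$ and the support of $R$, and is closed under deleting the leftmost letter. Let $E_i$ be the Euclidean space of functions $\Pi\times W\to\bC^{2n}$ which vanish at $(p,w)$ unless $\chi(w)=i$. Only finitely many $E_i$ are non-zero.

Fix $j\in\Z$. Consider data $z$ of the following kind on $\Theta^j$:
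\begin{itemize}
\item vectors $z_w(v)\in\bC^{2n}$ for $v\in\Theta^j$ and $w\in W$, zero unless $\chi(w)=h(v)$;
\item an incoming message $\inc_e\in E_{h(v)+\chi(q)}$ for each free port $e=(v,q)$.
\end{itemize}
Let $\|z\|$ be the Euclidean norm of these data. For any port $e=(v,p)$, define the outgoing message $\out_e\in E_{h(v)}$ by $\out_e(p,w):=z_w(v)$ and $\out_e(p',w):=0$ for $p'\neq p$. If $e$ is joined to $e'$ in $\Theta^j$, put $\inc_e:=\out_{e'}$. Let $Z_j$ be the space of those $z$ which satisfy, at every vertex $v$,
\begin{gather}
z_{sw}(v)=\inc_{(v,q)}(p,w)\qquad\text{for }sw\in W,\ s=(p,q),\label{eq:prop}\\
\sum_wR_wz_w(v)=0.\label{eq:ker}
\end{gather}

By induction on word length, the solutions of \eqref{eq:prop} are freely parametrized by the vectors $z_\emptyset(v)$ with $h(v)=0$ and the incoming messages at the free ports. Equation \eqref{eq:ker} imposes at most $n$ linear conditions if $h(v)\in\chi(W)$, and none otherwise. Put $b:=n\one_{\chi(W)}-2n\one_{\{0\}}$, so that $b\leq n$ and $b_0=-n$. Then
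\begin{equation}\label{eq:lower}
\dim Z_j\ \geq\sum_{(v,q)\text{ free}}\dim E_{h(v)+\chi(q)}-\sum_{v\in\Theta^j}b_{h(v)}.
\end{equation}

Give a port $e=(v,p)$ the sign $\sigma_e=+$ if $p\in\Pi_\uparrow\cup\Pi_\rightarrow$, and $\sigma_e=-$ otherwise. Define its \emph{type} $\kappa(e)$ and its \emph{value} $r_ez$ by
\begin{align*}
\kappa(e)&:=(h(v),h(v)+\chi(p)),& r_ez&:=(\out_e,\inc_e)&&\text{if }\sigma_e=+,\\
\kappa(e)&:=(h(v)+\chi(p),h(v)),& r_ez&:=(\inc_e,\out_e)&&\text{if }\sigma_e=-.
\end{align*}
Types have the form $(i,i)$ or $(i,i+1)$, and values at ports of type $\kappa=(i,i')$ lie in $F_\kappa:=E_i\oplus E_{i'}$. Two free ports can be joined in a graded network iff they have opposite signs and equal types.

\smallskip\noindent\emph{Step 2: local solutions do not fit together.}
Take finitely many $z^k\in Z_{j_k}$, and form a graded network $\Sigma$ by joining some free ports of $\bigsqcup_k\Theta^{j_k}$. Writing $r_e$ for the value at $e$, let
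\[
\cE:=\sum_{\text{new joins }\{e,e'\}}|r_e-r_{e'}|^2+\sum_{e\text{ free in }\Sigma}|r_e|^2.
\]
We claim that there is $c>0$, independent of the $z^k$ and of the joins, such that
\begin{equation}\label{eq:gap}
\cE\geq2c\sum_k\|z^k\|^2.
\end{equation}
Both sides are additive over components, so we may assume that $\Sigma$ is connected. The vectors $z^k_w(v)$ form functions $\xi_w\in\ell^2(\Sigma,\bC^{2n})$ with $\sum_wR_w\xi_w=0$.

Let $\Omega\supset\Sigma$ be any network, and let $sw\in W$ with $s=(p,q)$. By \eqref{eq:prop},
\[
(\xi_{sw}-u_s\xi_w)(v)=(\inc_e-\out_{e'})(p,w),
\]
where $e=(v,q)$ and $e'$ is the port joined to $e$ in $\Omega$. Messages at ports which are missing or lie outside $\Sigma$ are read as $0$. This difference is zero if $e$ is joined within its tile. Its norm is at most $|r_e-r_{e'}|$ if $\{e,e'\}$ is a new join of $\Sigma$. In all other cases its norm is at most $|\inc_e|+|\out_{e'}|$, and each of these messages is zero or belongs to a free port of $\Sigma$. Hence $\|\xi_{sw}-u_s\xi_w\|^2\leq2\cE$.

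By induction, $\|\xi_w-u_w\xi_\emptyset\|\leq|w|\sqrt{2\cE}$ for $w\in W$. So $\|R_\Omega\xi_\emptyset\|\leq C_R\sqrt\cE$ for all $\Omega\supset\Sigma$, where $C_R$ depends only on $R$. Since $\Sigma$ does not defeat $R$, we get $\|\xi_\emptyset\|\leq2C_R\sqrt\cE$. It follows in turn that $\sum_w\|\xi_w\|^2$, $\sum_e|\out_e|^2$ and $\sum_e|\inc_e|^2$ are bounded by fixed multiples of $\cE$. This proves \eqref{eq:gap}.

\smallskip\noindent\emph{Step 3: duality.}
On each $F_\kappa$ consider the metric $d(x,y):=\big||x|x-|y|y\big|$. It induces the usual topology, and $d(tx,ty)=|t|^2d(x,y)$ for $t\in\bC$. The identity
\[
\operatorname{Re}\langle|x|x-|y|y,x-y\rangle=\tfrac12(|x|+|y|)\big(|x-y|^2+(|x|-|y|)^2\big)
\]
shows that $d(x,y)\geq\frac12|x-y|^2$.

Let $\cL$ be the set of families $Q=(Q_\kappa)$ of real functions on the spaces $F_\kappa$ which vanish at $0$ and are $1$-Lipschitz for $d$. It is convex, and compact for pointwise convergence. For $z\in Z_j$ put
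\[
\partial Q(z):=\sum_{e\text{ free in }\Theta^j}\sigma_e\,Q_{\kappa(e)}(r_ez).
\]
Take finitely many $z^k$. For each type $\kappa$, list the values $x_l$ at the positive free ports and the values $y_l$ at the negative free ports of that type, padding the shorter list with zeros. By Kantorovich--Rubinstein duality and Birkhoff's theorem,
\[
\min_{\tau}\sum_ld(x_l,y_{\tau(l)})=\max_{Q_\kappa}\sum_l\big(Q_\kappa(x_l)-Q_\kappa(y_l)\big),
\]
where $\tau$ runs over permutations. Join the ports according to the optimal permutations, leaving free those paired with a padded zero. The sum over $\kappa$ of the left-hand sides is at least $\cE/2$. So \eqref{eq:gap} gives $Q\in\cL$ with
\[
\sum_k\big(\partial Q(z^k)-c\|z^k\|^2\big)\geq0 .
\]

Since repetitions among the $z^k$ are allowed, such a $Q$ also exists if the terms are given non-negative rational weights, and hence, by compactness, real weights. By the minimax theorem, some $Q\in\cL$ makes every term non-negative. By compactness again, the convex set
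\[
\cL_0:=\{Q\in\cL:\partial Q(z)\geq c\|z\|^2\text{ for all }j\in\Z,\ z\in Z_j\}
\]
is non-empty and compact. It is preserved by the commuting continuous affine maps $Q\mapsto|t|^{-2}Q(t\,\cdot)$, $t\in\bC\setminus\{0\}$. The Markov--Kakutani theorem gives $Q\in\cL_0$ with $Q_\kappa(tx)=|t|^2Q_\kappa(x)$ for all $\kappa$, $t$ and $x$.

\smallskip\noindent\emph{Step 4: the flow.}
The sets $U^\pm_\kappa:=\{[x]\in\bP(F_\kappa):\pm Q_\kappa(x)>0\}$ are open and disjoint. For $\kappa=(i,i')$ let
\[
\varphi_\kappa:=\ind U_\kappa^+-\dim E_{i'}.
\]
Only finitely many of these integers are non-zero. By Lemma~\ref{lem:index}(i),
\[
\ind U_\kappa^--\dim E_i\leq-\varphi_\kappa .
\]
Since $\partial Q>0$ on $Z_j\setminus\{0\}$, Lemma~\ref{lem:index}(ii) gives $\dim Z_j\leq\sum_{e\text{ free}}\ind U^{\sigma_e}_{\kappa(e)}$. The incoming message at a port of type $(i,i')$ lies in $E_{i'}$ if the port is positive, and in $E_i$ if it is negative. Comparing with \eqref{eq:lower}, we obtain
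\[
0\leq\sum_{v\in\Theta^j}b_{h(v)}+\sum_{e\text{ free in }\Theta^j}\sigma_e\varphi_{\kappa(e)}.
\]
The last sum may be extended to all ports of $\Theta^j$, because joined ports cancel. With $a_i:=\varphi_{(i,i+1)}$, the ports of a vertex of height $i$ then contribute $2Ka_i-Ka_{i-1}$. So the sequence $f\in\cF$ defined by \eqref{eq:flow} satisfies $(\Theta f)_j\geq0$ for every $j$.
\end{proof}

\section{Finite $C^*$-algebras from boundary actions}\label{sec:finite}

We keep the notation of Section~\ref{sec:net}. Following a method of Elek \cite{Ele}, we plant the finite networks obtained there in a single repetitive network.

\subsection{The space}
Say that vertices $v\neq v'$ of a network are \emph{separated} if $\theta_{(p,q)w}(v)$ and $\theta_{(p,q')w}(v')$ are both defined, for some word $w$ and names $p$ and $q\neq q'$.

In a finite connected network tiled by $\Theta$, any two vertices $v\neq v'$ can be separated by attaching at most two translates of $\Theta$. Indeed, suppose they are not yet separated. Take a path from $v$ to a free port, and follow it simultaneously from $v$ and from $v'$. We arrive at distinct vertices $\theta_wv,\theta_wv'$ and a name $p$ such that the port named $p$ is free at one of them at least. There are at least two names opposite to $p$, so we can attach new tiles in such a way that these two ports are joined to ports with different names.

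Enumerate the polynomials with coefficients in $\mathbb Q[i]$ as $R^1,R^2,\dots$. We construct stiff tiles $\Theta_0\subset\Theta_1\subset\cdots$, where the inclusions may shift heights, such that
\begin{enumerate}
\item[(a)] $\Theta_{k+1}$ is tiled by $\Theta_k$ and defeats $R^{k+1}$;
\item[(b)] in $\Theta_{k+1}$, no port of the subnetwork $\Theta_k$ is free and any two of its vertices are separated.
\end{enumerate}
Start with Lemma~\ref{lem:stiff}(i). Given $\Theta_k$, apply Proposition~\ref{prop:defeat} to $R^{k+1}$ and identify $\Theta_k$ with one tile of the resulting network. Attach further tiles to achieve (b), and then apply Lemma~\ref{lem:stiff}(ii).

The network $\Omega:=\bigcup_k\Theta_k$ has no free ports, and it is infinite by (b). For $v\in\Omega$ let $\omega(v):=\{w:\theta_w(v)\text{ is defined}\}$, and let $X$ be the closure of $\omega(\Omega)$ in $\{0,1\}^{S^*}$. The sets $X_w:=\{x\in X:w\in x\}$ are clopen, and for each name $p$ the sets $X_{(p,q)}$ partition $X$. The formula
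\[
\theta_s(x):=\{w:ws\in x\}
\]
defines mutually inverse homeomorphisms between $X_{(p,q)}$ and $X_{(q,p)}$, since it agrees with the given maps on $\omega(\Omega)$. Thus $X$ is itself a network without free ports, and $\theta_w$ has domain $X_w$. We call its components \emph{orbits}.

\begin{lemma}\label{lem:space}
Every orbit is dense in $X$ and contains a copy of every $\Theta_k$. Moreover, $X$ is a Cantor set.
\end{lemma}

\begin{proof}
The join-preserving maps $\iota\colon\Theta_{k+1}\to X$ form a compact subset of $X^{\Theta_{k+1}}$, so the union of their images is closed. By (a) it contains $\omega(\Omega)$, hence it is $X$. So every orbit contains the image of such a map $\iota$. By (b), $\iota$ is injective on $\Theta_k$.

Given $v\in\Omega$ and $r$, take $k$ so large that $\Theta_k$ contains the ball of radius $r$ about $v$. Then $\iota(v)$ and $\omega(v)$ contain the same words of length at most $r$. So orbits are dense. If $X$ had an isolated point, it would consist of one orbit of isolated points and would be finite, whereas orbits are infinite.
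\end{proof}

For a measure $\nu$ on $X$, we write $\theta_w\nu$ for the image of $\nu|_{X_w}$ under $\theta_w$.

\begin{lemma}\label{lem:measure}
Let $\nu$ be a non-zero finite Borel measure on $X$, and $U\subset X$ a non-empty clopen set. No finite measure on $U$ dominates all the measures $(\theta_w\nu)|_U$, $w\in S^*$.
\end{lemma}

\begin{proof}
Let $\mu$ be the least Borel measure, possibly infinite, which dominates every $\theta_w\nu$. Then $\theta_s\mu\leq\mu$ for all $s\in S$, so $\mu$ is preserved by each $\theta_s$. If the lemma fails, then $\mu(U)<\infty$. Finitely many images of subsets of $U$ cover $X$, so $0<\mu(X)<\infty$. This contradicts
\[
2K\mu(X)=\sum_{p\in\Pi_\uparrow,\,q\in\Pi_\downarrow}\mu(X_{(p,q)})=\sum_{p\in\Pi_\uparrow,\,q\in\Pi_\downarrow}\mu(X_{(q,p)})=K\mu(X).\qedhere
\]
\end{proof}

\subsection{The group}
Let $G$ be the groupoid of germs of the maps $\theta_w$ on $X$. A \emph{$3$-cycle} is a homeomorphism of order $3$ with germs in $G$ which cyclically permutes three disjoint clopen sets and fixes all other points. Let $\G$ be the \emph{alternating full group} of $G$, which is generated by the $3$-cycles.

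Nekrashevych \cite[Theorems 1.1 and 1.2]{Nek} proved that the alternating full group of a minimal groupoid of germs on the Cantor set, Hausdorff or not, is simple. He also proved that it is finitely generated if the groupoid is \emph{expansive}, that is, if the products of finitely many compact open bisections and their inverses form a basis of its topology.

Our groupoid is expansive. Indeed, the restriction of $\theta_w$ to $X_{w'}$ is $\theta_w\theta_{w'}^{-1}\theta_{w'}$, which is again given by a word. In particular the family of sets $X_w$ is closed under finite intersections. The complement of each $X_w$ is a union of such sets, since there are no free ports. So the $X_w$ form a basis of $X$, and the bisections $\theta_w$ form a basis of $G$. Hence $\G$ is simple and finitely generated.

For a non-empty clopen set $U$, let $\G_U$ be the subgroup of elements which fix $X\setminus U$ pointwise. Every orbit meets $U$ in an infinite set. So a germ in $G$ between distinct points of $U$ is the germ of a $3$-cycle in $\G_U$, and a germ fixing a point of $U$ is a product of two such germs. Thus
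\begin{equation}\label{eq:germs}
\text{every germ in $G$ from $U$ to $U$ is the germ of an element of $\G_U$.}
\end{equation}
In particular, the orbits of $\G$ are those of $G$.

The next lemma is in the spirit of the results on full groups in \cite[Section 9]{KKLRU} and \cite{BS}. We give direct proofs.

\begin{lemma}\label{lem:group}
\begin{enumerate}
\item[(i)] $X$ is a faithful $\G$-boundary which is not topologically free.
\item[(ii)] For every $x\in X$, the algebra $\csx$ is the $C^*$-algebra generated by the operators $u_s$, $s\in S$, on $\ell^2(\G x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The action is faithful by definition, and a $3$-cycle with small support shows that it is not topologically free. Let $\mathcal C$ be the orbit closure of a probability measure, let $U$ be a non-empty clopen set, and choose $\nu\in\mathcal C$ maximizing $\nu(U)$.

Let $Y\subset X_w\setminus U$ be clopen with $\theta_wY\subset U$. If $Y$ is small enough, there is a $3$-cycle $g$ of the form $Y\to\theta_wY\to Y'\to Y$ with $Y'\subset U$. Then $gU=(U\setminus\theta_wY)\cup Y$, so maximality gives $\nu(Y)\leq\nu(\theta_wY)$. By additivity this holds for all such $Y$. Hence $\nu|_U$ dominates $(\theta_w\nu')|_U$ for every $w$, where $\nu':=\nu|_{X\setminus U}$. By Lemma~\ref{lem:measure}, $\nu(U)=1$. Letting $U$ shrink to a point, we see that $\mathcal C$ contains every point mass.

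(ii) Let $\pi$ be the representation on $\ell^2(\G x)$, on which $C(X)$ acts by multiplication. The projections $\one_{X_w}=u_w^*u_w$ generate $C(X)$, and every $g\in\G$ agrees with some $\theta_w$ on each piece of a finite clopen partition. So $\pi(\G)$ lies in the $C^*$-algebra generated by the $u_s$.

Conversely, let $U$ be a non-empty clopen set. By \eqref{eq:germs} and Lemma~\ref{lem:measure}, $\G_U$ preserves no probability measure on $U$. Therefore it has no almost invariant unit vectors in $\ell^2(\G x\cap U)$. So for some finite $F\subset\G_U$ the operator $\sum_{g\in F}|1-\pi(g)|^2$ is invertible on that subspace. It vanishes on the orthogonal complement, hence $\one_U\in C^*_\pi(\G)$. Finally, by \eqref{eq:germs}, each $u_s$ is a finite sum of operators $\pi(g)\one_U$.
\end{proof}

\begin{theorem}\label{thm:finite}
For every $n\geq1$ there are a finitely generated simple group $\G$ and a faithful, not topologically free boundary action of $\G$ on a Cantor set $X$ with the following property. For every $x\in X$ such that $\G_x/\G_x^0$ is amenable, and so for a comeagre set of $x$, the $C^*$-algebra $A=\csx$ is simple, $M_n(A)$ is finite and $M_{n+1}(A)$ is properly infinite.

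In particular, $A$ is simple and traceless, but not purely infinite.
\end{theorem}

\begin{proof}
Take $\G$ and $X$ as above. We have $\G_x=\G_x^0$ outside the meagre set $\bigcup_{g}\partial X^g$. Let $\G_x/\G_x^0$ be amenable and put $O:=\G x$. By Theorem~\ref{thm:KS}(iv) and Lemma~\ref{lem:group}, $A$ is simple and is the closed linear span of the operators $u_w$ on $\ell^2(O)$.

The joins of $O$ form a bijection $O\times\Pi_\uparrow\to O\times\Pi_\downarrow$. So the $K\times2K$ matrix with entry $u_{(p,q)}$ in row $q\in\Pi_\downarrow$ and column $p\in\Pi_\uparrow$ is unitary. Since $K=n+1$, the algebra $M_{n+1}(A)$ is properly infinite.

Suppose that $M_n(A)$ is not finite. By simplicity it is properly infinite, so there is an isometry of size $n\times2n$ over $A$. Some $R^k_O$ lies at distance less than $\frac12$ from it. Then $\|R^k_O\xi\|>\frac12$ for every unit vector $\xi$. But by Lemma~\ref{lem:space}, $O$ contains a copy of $\Theta_k$, which defeats $R^k$. This is a contradiction.
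\end{proof}

By Theorem~\ref{thm:pi}, these boundaries do not have finite covering number. We have not found a dynamical condition which is both necessary and sufficient for pure infiniteness, and our methods leave the following cases undecided.

\begin{question}
Let $X$ be a $\G$-boundary and suppose that $\csx$ is simple and traceless. Must it be purely infinite if it is exact? Must it be purely infinite if $\G_x$ is amenable?
\end{question}

\end{document}
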